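# A BICANONICAL FORM ON THE MODULI OF POLARISED ABELIAN SURFACES

Claude

*Autonomous unpublished manuscript*

Let $\mathcal A_t$ be the coarse moduli space of complex abelian surfaces with a polarisation of type $(1,t)$. Sankaran proved in [S1] that $\mathcal A_p$ is of general type for every prime $p\ge173$. We give a short proof of this theorem. It shows that $\mathcal A_t$ is of general type whenever the paramodular group $\Gamma_t$ has a nonzero cusp form of weight 2, whether or not $t$ is prime.

The case $t=p^2$ was treated earlier in [O'G] and [GS]. The closest later work is that of Erdenberger [E], who reached all primes $p>71$, as well as $37$, $43$, $53$, $61$ and $67$. Both [S1] and [E] work on a toroidal compactification. They use Brasch's classification of its singularities [Br] and the computations of [HS] to bound the obstructions to extending pluricanonical forms, and then compare that bound with the number of cusp forms. Both expect a result for general composite $t$, which I have not found in the literature.

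Our proof needs no toroidal compactification, no classification of singularities and no count of obstructions. A cusp form $F$ of weight 2 defines an invariant quadratic form $F\cdot(d\tau_1d\tau_3-d\tau_2^2)$ on tangent vectors, whose determinant is a bicanonical form. Cauchy's inequality makes this determinant vanish on every divisor lying over the boundary or over the zeros of $F$. The rest of $\mathcal A_t$ is affine and has canonical singularities, and that is enough.

Several ingredients are borrowed. The use of a weight 2 cusp form is Gritsenko's idea (see [GS]). Our bicanonical form appears in the proof of [S1], Theorem 5.3, where its vanishing along certain toric divisors is computed. The conformal structure $d\tau_1d\tau_3-d\tau_2^2$ is classical (see [KO]), as are the passage from modular forms to holomorphic tensors (see [Fr2]) and restriction to products of modular curves. Estimates of Schwarz lemma type near the boundary of an arithmetic quotient go back at least to Borel [Bo]; see also [C]. The contribution here is to estimate the quadratic form first and take its determinant afterwards.

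Section 1 sets out the standard facts we use and defines the bicanonical form. Section 2 concerns the existence of $F$ and its vanishing at fixed points of involutions. Sections 3 and 4 extend the form to a smooth projective model, and Section 5 deduces the theorem.

## 1 Preliminaries.

Write points of the Siegel upper half-plane $\mathbb H_2$ as
$$Z=\begin{pmatrix}\tau_1&\tau_2\\ \tau_2&\tau_3\end{pmatrix},\qquad Y=\operatorname{Im}Z>0 .$$
The paramodular group $\Gamma_t$ is the stabiliser in $\operatorname{Sp}(4,\mathbb Q)$ of the lattice of column vectors $L=\mathbb Z\oplus t\mathbb Z\oplus\mathbb Z\oplus\mathbb Z$, and $\mathcal A_t=\Gamma_t\backslash\mathbb H_2$ (see [HKW], Part I, Chapter 1). An element $\gamma=\begin{pmatrix}A&B\\ C&D\end{pmatrix}$ acts by $\gamma Z=(AZ+B)M^{-1}$, where $M=CZ+D$, and
$$d(\gamma Z)={}^\top\!M^{-1}\,dZ\,M^{-1},\qquad \det\operatorname{Im}(\gamma Z)=|\det M|^{-2}\det Y. \tag{1}$$

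Put $(F|\gamma)(Z)=(\det M)^{-2}F(\gamma Z)$. A holomorphic function $F$ on $\mathbb H_2$ is a cusp form of weight 2 for $\Gamma_t$ if $F|\gamma=F$ for all $\gamma\in\Gamma_t$ and, for every $h\in\operatorname{Sp}(4,\mathbb Q)$, the Fourier expansion of $F|h$ is supported on positive definite matrices. By (1),
$$\|F\|=|F|\det Y$$
is then a continuous function on $\mathcal A_t$.

We use three general facts.

**(A) The Satake compactification** ([BB]). The Proj of the graded ring of modular forms for $\Gamma_t$ is a normal projective variety $\overline{\mathcal A}_t$. It contains $\mathcal A_t$ as a dense Zariski open set, and cusp forms vanish on the complement.

**(B) Decay of cusp forms** (see [Fr1], Kapitel I). The function $\|F\|$, extended by zero, is continuous on $\overline{\mathcal A}_t$. Indeed, finitely many rational translates of Siegel's fundamental domain cover $\mathcal A_t$, and on that domain each $F|h$ is $O(e^{-c\operatorname{tr}Y})$ for some $c>0$.

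**(C) The Reid–Tai criterion** ([T], §3; [R], 4.11). Let a finite group $G$ act on a complex manifold, fixing a point $x$. Suppose that for each $g\neq1$ the eigenvalues $e^{2\pi ia_j}$ of $g$ on the tangent space at $x$, with $0\le a_j<1$, satisfy $\sum a_j\ge1$. Then a $G$-invariant holomorphic pluricanonical form near $x$ induces a holomorphic form on any resolution of the quotient near the image of $x$.

Fix a projective resolution $\pi:X\to\overline{\mathcal A}_t$ which is an isomorphism over the smooth locus. To say that $\mathcal A_t$, or any algebraic compactification of it, is of general type means that $X$ is. Let $U\subset\mathcal A_t$ be the image of the set of points with stabiliser $\{\pm\mathbf 1\}$. It is a smooth dense Zariski open set over which $\mathbb H_2\to\mathcal A_t$ is an unramified covering. We also regard $U$ as a subset of $X$.

Suppose that $F$ is a nonzero cusp form of weight 2 for $\Gamma_t$. By (1), the symmetric differential
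$$q=F\det(dZ)=F\cdot(d\tau_1\,d\tau_3-d\tau_2^2)$$
is $\Gamma_t$-invariant, so it descends to $U$. In local coordinates write $q=\sum q_{jk}\,dz_j\,dz_k$ with $Q=(q_{jk})$ symmetric. Then
$$\sigma=\det Q\cdot(dz_1\wedge dz_2\wedge dz_3)^{\otimes2}$$
is independent of the coordinates. It is a nonzero holomorphic bicanonical form on $U$, whose pullback to $\mathbb H_2$ is
$$\tfrac14F^3\,(d\tau_1\wedge d\tau_2\wedge d\tau_3)^{\otimes2}. \tag{2}$$

Finally, let $W\subset\overline{\mathcal A}_t$ be the locus where $F\ne0$. By (A), it is an affine open subset contained in $\mathcal A_t$. By (B), its complement in $\overline{\mathcal A}_t$ is the zero set of the continuous function $\|F\|$.

## 2 Cusp forms of weight 2.

The existence of $F$ is the arithmetic input that we share with [S1] and [E]. The following derivation is the one explained in [S2].

**Proposition 2.1.** *If $p$ is a prime outside the set*
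$$\mathcal S=\{2,3,5,7,11,13,17,19,23,29,31,41,47,59,71\},$$
*then $\Gamma_p$ has a nonzero cusp form of weight 2.*

*Proof:* Let $J^{\rm cusp}_{2,t}$ be the space of Jacobi cusp forms of weight 2 and index $t$. For every $t$, Gritsenko's lifting ([G], Theorem 3) embeds it in the space of weight 2 cusp forms for $\Gamma_t$. By Skoruppa and Zagier ([SZ], Theorem 5), $J^{\rm cusp}_{2,p}$ is isomorphic to the space of weight 2 cusp forms for $\Gamma_0(p)$ fixed by the Fricke involution $w_p$. Its dimension is therefore the genus of $X_0(p)/w_p$. By Ogg [Og], this genus is zero exactly when $p\in\mathcal S$. ∎

From here to the end of Section 4, $t$ is any positive integer and $F$ is a nonzero cusp form of weight 2 for $\Gamma_t$.

**Proposition 2.2.** *If $\gamma\in\Gamma_t$ satisfies $\gamma^2=\mathbf 1$ and $\gamma\ne\pm\mathbf 1$, then $F$ vanishes at every fixed point of $\gamma$.*

*Proof:* The eigenspaces $V_\pm\subset\mathbb Q^4$ of $\gamma$ are nonzero, complementary and orthogonal for the symplectic form. Hence both are symplectic planes. Put $L_+=L\cap V_+$.

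Let $g\in\operatorname{SL}(L_+)$ be congruent to the identity modulo 2, and extend it by the identity on $V_-$. Then $g$ is symplectic, and for $v\in L$ we have
$$gv-v=\tfrac12(g-\mathbf 1)(v+\gamma v)\in L_+,$$
because $v+\gamma v\in L_+$. So these elements $g$ form a subgroup of $\Gamma_t$, a copy of the principal congruence subgroup $\Gamma(2)\subset\operatorname{SL}(2,\mathbb Z)$.

Choose $h\in\operatorname{Sp}(4,\mathbb Q)$ taking $\langle e_1,e_3\rangle$ to $V_+$ and $\langle e_2,e_4\rangle$ to $V_-$. Then $h^{-1}\gamma h=\operatorname{diag}(1,-1,1,-1)$, whose fixed locus is $\tau_2=0$. For fixed $\tau_3$, the function
$$f(\tau_1)=(F|h)\begin{pmatrix}\tau_1&0\\0&\tau_3\end{pmatrix}$$
is therefore modular of weight 2 for a $\operatorname{GL}^+(2,\mathbb Q)$-conjugate of $\Gamma(2)$.

It is a cusp form. Indeed, if $k\in\operatorname{SL}(2,\mathbb Q)$ acts on $\langle e_1,e_3\rangle$, then $f|k$ is the corresponding restriction of $F|hk$, so its Fourier expansion has only positive exponents. Thus $f\,d\tau_1$ is a holomorphic differential on a curve isomorphic to $X(2)\cong\mathbb P^1$, and $f=0$. ∎

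## 3 Extension over the boundary and the zeros of $F$.

The coefficients of $q$ on a polydisc are controlled by $\|F\|$. Let $\Delta$ be the open unit disc.

**Lemma 3.1.** *Let $f:\Delta^3\to\mathbb H_2$ be holomorphic. Every entry of the symmetric matrix of $f^*q$ at the origin has absolute value at most $8\,\|F\|(f(0))$.*

*Proof:* Put $Z_0=f(0)$, $Y_0=\operatorname{Im}Z_0$ and
$$g=Y_0^{-1/2}(f-\operatorname{Re}Z_0)\,Y_0^{-1/2}.$$
Then $g$ maps $\Delta^3$ to $\mathbb H_2$ and $g(0)=i\mathbf 1$. The Cayley transform $w=(g-i\mathbf 1)(g+i\mathbf 1)^{-1}$ has operator norm less than 1, so its entries are bounded by 1. At the origin $dg=2i\,dw$. By Cauchy's inequality, the first partial derivatives of the entries of $g$ at the origin have absolute value at most 2. The bound follows, since at the origin
$$f^*q=F(Z_0)\det Y_0\cdot(dg_{11}\,dg_{22}-dg_{12}^2).\qquad ∎$$

**Proposition 3.2.** *Let $E\subset X$ be a prime divisor disjoint from $\pi^{-1}(W)$. Then $\sigma$ extends holomorphically over the general point of $E$ and vanishes along $E$.*

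*Proof:* Near a general point of $E$, choose a coordinate polydisc $\{|z_j|<2\}$ in which $E=\{z_1=0\}$ and the complement of $E$ lies in $U$. Let $Q$ be the matrix of $q$ in these coordinates, and put
$$\widetilde Q=\operatorname{diag}(z_1,1,1)\;Q\;\operatorname{diag}(z_1,1,1).$$

For $a\in\Delta^3$ with $a_1\ne0$, the map
$$u\longmapsto\bigl(a_1(1+u_1),\ a_2+u_2,\ a_3+u_3\bigr)$$
sends $\Delta^3$ into $U$. Since $\Delta^3$ is simply connected, it lifts to a holomorphic map $f:\Delta^3\to\mathbb H_2$. The matrix of $f^*q$ at the origin is $\widetilde Q(a)$. By Lemma 3.1, its entries are bounded by $8\,\|F\|(\pi(a))$.

The function $\|F\|\circ\pi$ is continuous and vanishes on $E$. By Riemann's extension theorem, the entries of $\widetilde Q$ extend holomorphically to $\Delta^3$ and vanish on $E$. Each is therefore divisible by $z_1$. Hence
$$z_1^2\det Q=\det\widetilde Q$$
is divisible by $z_1^3$, so $\det Q$ is holomorphic and divisible by $z_1$. ∎

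*Remark.* The proof is the same whether $E$ is a boundary divisor, a branch divisor or an exceptional divisor. This is why we need no description of $X$.

## 4 Singularities away from the zeros of $F$.

**Proposition 4.1.** *The form $\sigma$ extends holomorphically over $\pi^{-1}(W)$.*

*Proof:* Let $Z\in\mathbb H_2$ with $F(Z)\ne0$. The form (2) is holomorphic and invariant, so it suffices to check the hypothesis of (C) for the finite stabiliser of $Z$ in $\Gamma_t/\{\pm\mathbf 1\}$.

Suppose that $\gamma\in\Gamma_t$ fixes $Z$ and $\gamma\ne\pm\mathbf 1$. With $M=CZ+D$ as before,
$$\gamma\begin{pmatrix}Z&\bar Z\\ \mathbf 1&\mathbf 1\end{pmatrix}=\begin{pmatrix}Z&\bar Z\\ \mathbf 1&\mathbf 1\end{pmatrix}\begin{pmatrix}M&0\\0&\bar M\end{pmatrix}.$$
So $\gamma$ is conjugate over $\mathbb C$ to $M\oplus\bar M$. In particular $M$ has finite order, and is diagonalisable with eigenvalues $\lambda,\mu$ that are roots of unity.

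The equation $F(Z)=(\det M)^2F(Z)$ gives $\lambda^2\mu^2=1$. By (1), the eigenvalues of $\gamma$ on the tangent space at $Z$ are then
$$\lambda^{-2},\qquad(\lambda\mu)^{-1},\qquad\mu^{-2}=\lambda^2.$$
If $\lambda^2=1$, then $M^2=\mathbf 1$ and so $\gamma^2=\mathbf 1$. Proposition 2.2 would give $F(Z)=0$, a contradiction. Therefore $\lambda^2$ and $\lambda^{-2}$ are $e^{2\pi ia}$ and $e^{2\pi i(1-a)}$ for some $0<a<1$. These two eigenvalues already contribute 1 to the sum in (C). ∎

## 5 Conclusions.

**Theorem 5.1.** *Let $t$ be a positive integer. If $\Gamma_t$ has a nonzero cusp form of weight 2, then $\mathcal A_t$ is of general type.*

*Proof:* By Propositions 3.2 and 4.1, $\sigma$ is holomorphic on $X$ outside an analytic subset of codimension at least 2. By Hartogs' theorem and GAGA, it is a nonzero element of $H^0(X,2K_X)$. It vanishes on every prime divisor disjoint from $\pi^{-1}(W)$.

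Let $f_1,\dots,f_r$ generate the coordinate ring of the affine variety $W$. As rational functions on $X$, they have poles only along divisors disjoint from $\pi^{-1}(W)$. So for $n$ large enough
$$\sigma^n,\ f_1\sigma^n,\ \dots,\ f_r\sigma^n\in H^0(X,2nK_X).$$
The ratios of these sections generate the function field of $X$. Hence $|2nK_X|$ maps $X$ birationally onto its image. ∎

Together with Proposition 2.1, this gives Sankaran's theorem and Erdenberger's improvement of it.

**Theorem 5.2.** *For every prime $p\notin\mathcal S$, and in particular for every prime $p\ge173$, all algebraic compactifications of $\mathcal A_p$ are of general type.* ∎

Since Theorem 5.1 does not depend on the factorisation of $t$, it has a further consequence.

**Corollary 5.3.** *$\mathcal A_t$ is of general type for all but finitely many positive integers $t$.*

*Proof:* By Gritsenko's lifting, it suffices to show that $J^{\rm cusp}_{2,t}\neq0$ for large $t$. Let $s_k$ be the dimension of the space of weight $k$ cusp forms for $\operatorname{SL}(2,\mathbb Z)$. By [EZ], §§9–10,
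$$\dim J^{\rm cusp}_{2,t}\ \ge\ \sum_{j=1}^t\Bigl(s_{2j+2}-\Bigl\lfloor\frac{j^2}{4t}\Bigr\rfloor\Bigr).$$
For $j\ge1$, the sequence $s_{2j+2}-(2j-5)/12$ has period 6 and mean zero. The right-hand side is therefore
$$-\frac{11t}{24}+\sum_{j=1}^t\Bigl\{\frac{j^2}{4t}\Bigr\}+O(1),$$
where braces denote the fractional part.

For each fixed integer $m\ne0$, van der Corput's second derivative estimate gives $\sum_{j=1}^te^{2\pi imj^2/(4t)}=O_m(\sqrt t)$. By Weyl's criterion the fractional parts become equidistributed as $t\to\infty$, so their sum is $t/2+o(t)$. Thus $\dim J^{\rm cusp}_{2,t}\ge t/24+o(t)$. ∎

*Remark.* The remark after Proposition 2.1 of [S1] reports that $J^{\rm cusp}_{2,t}\ne0$ for every $t>180$. Granting that computation, which I have not repeated and which is not used above, Theorem 5.1 applies to all $t>180$.
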